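\documentclass{amsart}

\usepackage{amsmath, amssymb}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\un}{\underline{n}}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cur}{Cur}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sli}{sl}
\DeclareMathOperator{\spl}{sp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
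\newtheorem{remark}[theorem]{Remark}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\title[Simple linearly compact and conformal Lie algebras]{Simple linearly compact Lie algebras and Lie conformal algebras in prime characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify simple linearly compact Lie algebras and simple finite Lie conformal algebras over an algebraically closed field of characteristic $p>3$. For every $p>0$ we prove that a simple linearly compact Lie superalgebra is the closure of a union of finite-dimensional simple subalgebras.
\end{abstract}

\maketitle

\section*{Introduction}

Finite conformal algebras and pseudoalgebras are studied through their annihilation algebras, which are linearly compact. In characteristic $0$, Cartan's theorem \cite{Car,G2} states that an infinite-dimensional simple linearly compact Lie algebra belongs to one of four series $W$, $S$, $H$, $K$ of Lie algebras of formal vector fields. This theorem and its super version \cite{K2} underlie the classification of simple finite objects in the Lie case \cite{DK,BDK,FK} and, through the Tits--Kantor--Koecher construction, in the Jordan case \cite{Zel,Kol,CK,KR}. In this paper we prove Cartan's theorem in characteristic $p>3$ and apply it to conformal algebras.

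Kostrikin and Shafarevich \cite{KS} carried the four series over to characteristic $p$ by replacing power series with divided powers. Each variable then has a \emph{height}, and the algebra is finite-dimensional when all heights are finite. Kac \cite{K1} and Wilson \cite{Wil} described the filtered deformations of these algebras. The classification of finite-dimensional simple Lie algebras for $p>3$ was achieved by Block, Wilson, Strade and Premet \cite{BW,PS2,St}; in addition to the classical algebras and the four series, it contains the Melikyan algebras for $p=5$. In infinite dimension, the closest results we know are those of \cite{K1}, where the associated graded algebra is assumed to be of Cartan type, and of Bahturin and Strade \cite{BS}, who applied the finite-dimensional classification to simple Lie algebras that are assumed to be locally finite. To our knowledge, the analog of Cartan's theorem itself has remained open.

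We show that for $p>3$ an infinite-dimensional simple linearly compact Lie algebra is of type $W$, $S$, $H$, $K$ or Melikyan, with at least one infinite height (Theorem~\ref{thm.cartan}). A simple finite Lie conformal algebra is then either a current algebra, or is built from one of these algebras with exactly one infinite height, a derivation, and an additive polynomial (Theorem~\ref{thm.conformal}). Thus all five types occur, whereas in characteristic $0$ the only simple finite Lie conformal algebra besides the currents is the Virasoro algebra.

The proofs in characteristic $0$ start from the fact that a Lie algebra with a faithful irreducible finite-dimensional representation is reductive. This is false in characteristic $p$, and overcoming its failure is the main difficulty of the finite-dimensional theory. We do not repeat that theory. We use instead that the $p$th power of a derivation is a derivation, and construct commuting derivations over which the dual of the algebra is a finitely generated module. Their joint kernels lead to a chain of finite-dimensional \emph{simple} subalgebras with dense union (Theorem~\ref{thm.approx}). This theorem has no counterpart in characteristic $0$. It uses no classification, and it holds for $p=2,3$ and for superalgebras, where the finite-dimensional simple algebras are not known.

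Section~\ref{sec1} contains preliminaries on linearly compact Lie algebras and the list of examples. Section~\ref{sec2} does the same for conformal algebras. The approximation theorem and Cartan's theorem are proved in Section~\ref{sec3}, and conformal algebras are classified in Section~\ref{sec4}. Our lists involve differential forms and derivations as parameters; we do not reduce these to normal form.

The base field $\FF$ is algebraically closed of characteristic $p>0$.

\section{Preliminaries: Linearly compact Lie algebras}\label{sec1}

\subsection{Linearly compact superalgebras}\label{ss.lc} A topological vector space $L$ is {\em linearly compact} if it is a product of copies of the discrete space $\FF$. We use the following facts \cite{G1}, which do not depend on the characteristic. Taking annihilators identifies the closed subspaces of $L$ with the subspaces of the continuous dual $L^*$, and open subspaces correspond to finite-dimensional ones. Finite sums and continuous images of closed subspaces are closed. If a decreasing sequence of closed subspaces has zero intersection, then every open subspace contains one of its terms.

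In Sections~\ref{ss.lc}--\ref{ss.ideals}, \ref{ss.comm} and~\ref{ss.simple} we allow Lie superalgebras, with all subspaces homogeneous and with zero odd part if $p=2$. Elsewhere the algebras are purely even. A linearly compact Lie superalgebra is {\em simple} if it is non-abelian and has no nonzero proper closed ideals. Derivations are always even and continuous.

If $U\subset L$ is an open subspace, then $\{x\in U\,|\,[x,L]\subset U\}$ is an open subalgebra, by continuity of the bracket. Hence every nonzero $L$ has a maximal proper open subalgebra.

A {\em $p$-polynomial} is a polynomial of the form $\sum c_it^{p^i}$. A $p$-polynomial in a derivation is again a derivation. Every nonzero polynomial $g$ divides nonzero $p$-polynomials of arbitrarily large degree, because the powers $t^{p^i}$ are linearly dependent modulo $g$.

\subsection{Transitive pairs} A pair $(L,L_0)$ is {\em transitive} if $L_0$ is an open subalgebra of $L$ containing no nonzero ideal of $L$. It is {\em primitive} if, in addition, $L_0$ is a maximal subalgebra. The {\em canonical filtration} of a transitive pair is given by
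\begin{equation*}
L_{-1}=L,\qquad L_{j+1}=\{x\in L_j\,|\,[x,L]\subset L_j\},\quad j\geq 0.
\end{equation*}
We have $[L_i,L_j]\subset L_{i+j}$. The $L_j$ are open and have zero intersection, so they form a base of neighborhoods of $0$. In particular, finite-dimensional subalgebras of $L_1$ are nilpotent. If $C$ is a subalgebra with $C+L_0=L$, then $C\cap L_j$ is the canonical filtration of $(C,C\cap L_0)$, and $C\cap L_0$ contains no nonzero ideal of $C$.

Put $V=L/L_0$ and $F_j=L_{j+1}^\perp\subset L^*$. The {\em degree} of a nonzero $\xi\in L^*$ is the least $j\geq -1$ with $\xi\in F_j$. The transpose of $\ad x$ maps $F_j$ to $F_{j+1}$, and the induced operator of degree $1$ on
\begin{equation*}
M=M(L)=\bigoplus_j F_j/F_{j-1}=\bigoplus_j(\gr_jL)^*
\end{equation*}
depends only on the image of $x$ in $V$. These operators supercommute. Since no nonzero element of $\gr_jL$, $j\geq 0$, commutes with $V$, they generate $M$ from $M_{-1}$. Thus $M$ is a finitely generated graded module over the polynomial algebra $S(V_{\bar 0})$. This is the classical symbol module, cf.~\cite{GS}. Its Krull dimension $r$ is the {\em growth} of the pair: $\dim L/L_j$ grows as $j^r$.

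\subsection{Ideals}\label{ss.ideals} Closed nonzero ideals of a primitive algebra have finite codimension, cf.~\cite{G2}. We need a version of this fact for subalgebras that agree with $L$ only to a finite order.

\begin{lemma}\label{lem.ideals} For a primitive pair $(L,L_0)$ there is an integer $s\geq 0$ with the following property. Let $C$ be a subalgebra such that $C+L_N=L$, $N\geq s+2$, and let $I$ be a nonzero ideal of $C$. Then $I+L_0=L$, and $I+L_{N-1}$ is an ideal of $L$ containing $L_s$. In particular, every nonzero closed ideal of $L$ contains $L_s$.
\end{lemma}

\begin{proof} The elements of $M$ killed by $V$ form a finitely generated, hence finite-dimensional, submodule. Dually, there is $s\geq0$ such that $[V,\gr_{j+1}L]=\gr_jL$ for all $j\geq s$.

We have $[L,I]\subset I+L_{N-1}$, so $I+L_0$ is a subalgebra. Since $I\not\subset L_0$, it equals $L$. For $s\leq j\leq N-2$ we get
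\begin{equation*}
L_j\subset [L,L_{j+1}]+L_{j+1}\subset [I,C\cap L_{j+1}]+L_{j+1}\subset I+L_{j+1}.
\end{equation*}
Therefore $I+L_s=I+L_{N-2}=I+L_{N-1}$. This subspace is an ideal, because $[L,I+L_{N-1}]\subset I+L_{N-2}$. For the last claim take $C=L$ and let $N\to\infty$.
\end{proof}

\begin{lemma}\label{lem.quot} Let $L$ be a nonzero linearly compact Lie algebra.

(a) If $[L,L]$ is dense, then $L$ has a simple quotient.

(b) If $L$ is simple, then every continuous linear map $T:L\to L$ commuting with $\ad L$ is a scalar.
\end{lemma}

\begin{proof} Let $L_0$ be a maximal open subalgebra.

(a) After factoring out the largest ideal contained in $L_0$, we may assume that $(L,L_0)$ is primitive. By Lemma~\ref{lem.ideals}, nonzero closed ideals have finite codimension. So there is a maximal proper closed ideal, and the quotient by it is not abelian.

(b) For $x\in L_1$ we have $[Tx,L]=[x,TL]\subset L_0$. As $L_0$ is its own normalizer, $Tx\in L_1$. If $c$ is an eigenvalue of $T$ on $L/L_1$, then $(T-c)L$ is a proper closed ideal, so it is zero.
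\end{proof}

\subsection{Divided powers} Let $\un=(n_1,\dots,n_m)$, where each {\em height} $n_i$ is a positive integer or $\infty$. The algebra $\co(m;\un)$ consists of all formal series in the monomials $x^{(a)}$, $0\leq a_i<p^{n_i}$, with the product $x^{(a)}x^{(b)}=\binom{a+b}{a}x^{(a+b)}$. The derivation $\d_i$ lowers $a_i$ by $1$. The vector fields $\sum f_i\d_i$, $f_i\in\co(m;\un)$, form a linearly compact Lie algebra $W(m;\un)$.

When all heights are infinite we write simply $\co$ and $W$. Let $W_j$ consist of the fields whose coefficients have no terms of degree $\leq j$. This is the canonical filtration of $(W,W_0)$. The associated graded algebra of a subalgebra of $W$ is identified with the span of the lowest terms of its elements. The algebra $W$ acts by Lie derivatives on the spaces $\Omega^q$ of differential forms with coefficients in $\co$. We denote by $W(m;\un)^\omega$ the annihilator of a form $\omega$ in $W(m;\un)$.

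For finite $n_i$ put $z_i=\d_i^{p^{n_i}}$. Then $\co(m;\un)$ is the joint kernel of the derivations $z_i$ in $\co$, and $W(m;\un)$ is their centralizer in $W$.

The next two lemmas are forms of the standard realization theorem, cf.~\cite{Bla,Rad}.

\begin{lemma}\label{lem.coind} Let $E$ be $W$ or $\Omega^q$, and let $E\to\bar E$ be evaluation at the origin. Let $\fg\subset W$ be a subalgebra with $\fg+W_0=W$, and put $\fg_0=\fg\cap W_0$. For any $\fg$-module $A$, every $\fg_0$-module map $A\to\bar E$ has a unique lift to a $\fg$-module map $A\to E$.
\end{lemma}

\begin{proof} It suffices to show that the natural map $E\to\Hom_{U(\fg_0)}(U(\fg),\bar E)$ is bijective. Choose $y_i\in\fg$ with $y_i\equiv\d_i\bmod W_0$. By the PBW theorem, an element of the target is an arbitrary family of values on the ordered monomials $y^a$. If $e\in E$ has constant coefficients and $|b|\geq|a|$, then the value of $y^a(x^{(b)}e)$ at the origin is $\delta_{ab}e$. So the map is unitriangular.
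\end{proof}

\begin{lemma}\label{lem.extend} Let $(L,L_0)$ be a transitive pair and $\fs$ a subalgebra with $\fs+L_0=L$. Let $\rho:\fs\to W$ be an embedding such that $\rho(\fs)+W_0=W$ and $\rho^{-1}(W_0)=\fs\cap L_0$. Then $\rho$ extends to a continuous embedding $L\to W$ with $\rho^{-1}(W_j)=L_j$ for all $j$.
\end{lemma}

\begin{proof} By Lemma~\ref{lem.coind}, the map $L\to L/L_0\simeq W/W_0$ lifts to an $\fs$-module map $\rho:L\to W$, which extends the given one by uniqueness. The expression $\rho[x,y]-[\rho x,\rho y]$ defines an $\fs$-module map $L\otimes L\to W$. It vanishes if $x$ or $y$ is in $\fs$, and lies in $W_0$ if $x,y\in L_0$. Hence all its values lie in $W_0$, and it is zero by uniqueness. As $\rho^{-1}(W_0)=L_0$ and $\rho(L)+W_0=W$, induction gives $\rho^{-1}(W_j)=L_j$.
\end{proof}

\subsection{Finite-dimensional simple Lie algebras}\label{ss.fd} Let $p>3$ and let all heights be finite. For $m=2l+1\geq3$, the contact algebra $K(m;\un)$ consists of the fields in $W(m;\un)$ that multiply the form $dx_m+\sum_{i\leq l}(x_idx_{i+l}-x_{i+l}dx_i)$ by a function. It is graded by $\deg x_m=2$ and $\deg x_i=1$ for $i<m$. Its derived algebra $K(m;\un)^{(1)}$ is simple and omits at most the one-dimensional top component. For $p=5$ and $m=2$ there is the simple Melikyan algebra $\cm(\un)$. As a space it is the sum of $\co(2;\un)$ and two copies of $W(2;\un)$, and it has a grading of depth $3$ \cite[I, Section 4.3]{St}. The algebras of each of these series increase with $\un$, compatibly with the gradings.

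We quote the classification together with the description of filtered algebras of Cartan type; see \cite{PS1,PS2} and \cite[I, Chapters 4 and 6]{St}.

\begin{theorem}[Block, Wilson, Strade, Premet]\label{thm.bwsp} Let $p>3$. A finite-dimensional simple Lie algebra $\fs$ is either classical, and hence restricted, or is of one of the following types, with finite heights:
\begin{enumerate}
\item $\fs\simeq W(m;\un)$, $K(m;\un)^{(1)}$ or $\cm(\un)$;
\item $\fs$ is isomorphic to a subalgebra of $W(m;\un)$ such that $G^{(2)}\subset\gr\fs\subset G$, where $G=W(m;\un)^{\omega_0}$. Here either $\omega_0=dx_1\wedge\dots\wedge dx_m$, $m\geq 3$ (type $S$), or $\omega_0=\sum_{i\leq l}dx_i\wedge dx_{i+l}$, $m=2l$ (type $H$).
\end{enumerate}
\end{theorem}

In case (2), the second derived algebra $G^{(2)}$ has codimension at most $m+1$ in $G$. It contains the components of $G$ of degrees $-1$ and $0$, and the latter is $\sli_m$ or $\spl_m$.

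The {\em natural subalgebra} of $\fs$ is $\fs\cap W_0$ in types $W,S,H,K$, and the sum of the components of non-negative degree in the Melikyan case. It is a maximal subalgebra. We need its intrinsic characterization. Recall that the {\em depth} of a maximal subalgebra $\fq\subset\fs$ is the number of steps in which the chain $\fs_{(-i-1)}=\fs_{(-i)}+[\fs_{(-i)},\fs_{(-1)}]$ reaches $\fs$, where $\fs_{(0)}=\fq$ and $\fs_{(-1)}/\fq$ is an irreducible $\fq$-submodule of $\fs/\fq$.

\begin{theorem}[{\cite{PS1}, \cite[I, Sections 4.2--4.3]{St}, \cite{Kuz}}]\label{thm.natural} Let $p>3$. In types $W,S,H,K$ the natural subalgebra is the only subalgebra of codimension $m$. In a Melikyan algebra it is the only maximal subalgebra of codimension $5$ and depth $3$.
\end{theorem}

\subsection{Examples with infinite heights}\label{ss.examples} Let $p>3$ and let at least one height be infinite. We have already defined $W(m;\un)$. Define $K(m;\un)$ and $\cm(\un)$ by taking the union of the corresponding graded algebras over all finite $\un'\leq\un$ and completing it with respect to the grading.

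For a linear form $\ell=\sum c_ix_i$ put $e^\ell=\sum_a c^ax^{(a)}\in\co$, so that $\d_ie^\ell=c_ie^\ell$. A form $\omega\in\Omega^q$ is {\em admissible} for $\un$ if $\omega=e^\ell\omega'$ for some $\ell$ and some form $\omega'$ with coefficients in $\co(m;\un)$. We consider admissible {\em volume forms} ($q=m\geq 3$, $\omega(0)\neq0$) and admissible {\em symplectic forms} ($q=2$, $d\omega=0$, $\omega(0)$ non-degenerate).

\begin{proposition}\label{prop.examples} (a) The algebras $W(m;\un)$, $K(m;\un)$ and $\cm(\un)$ are simple.

(b) For an admissible volume or symplectic form $\omega$, the algebra $W(m;\un)^\omega$ has a smallest nonzero closed ideal. This ideal is open, infinite-dimensional and simple.
\end{proposition}

\begin{proof} (a) Let $X$ be one of these algebras and $X_0$ its part of non-negative degree. Then $X$ is the completion of an increasing union of finite-dimensional simple graded algebras. In each of them, and hence in $X$, no nonzero element of degree $\geq0$ commutes with the negative part. So $X_0$ contains no nonzero ideal. It is maximal because the natural subalgebras are. By Lemma~\ref{lem.ideals} a nonzero closed ideal is open. It therefore meets, and thus contains, all large terms of the union.

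(b) Put $X=W(m;\un)^\omega$ and $X_0=X\cap W_0$. For a $(q-2)$-form $\beta$ with coefficients in $\co(m;\un)$, define a field $D$ by $i_D\omega=d(e^\ell\beta)$, that is, by $i_D\omega'=d\beta+d\ell\wedge\beta$. Then $D\in X$. If $\beta$ is homogeneous and $d\beta\neq0$, the lowest term of $D$ is the field corresponding to $d\beta$ under $\omega(0)$. Hence $X$ is infinite-dimensional. Taking $\beta$ with coefficients of degree at most $3<p$, we see that $X+W_0=W$, that $\gr_0X$ is $\sli_m$ or $\spl_m$, and that $[\gr_{-1}X,\gr_1X]=\gr_0X$.

Since $\gr_0X$ acts irreducibly on $X/X_0$, the pair $(X,X_0)$ is primitive. By Lemma~\ref{lem.ideals}, $X$ has a smallest nonzero closed ideal $I$, which is open and satisfies $I+X_0=X$. Then $\gr_0I=\gr_0X$, so $(I,I\cap X_0)$ is primitive too. Let $J$ be the smallest nonzero closed ideal of $I$. It is open and $J+X_0=X$, so it is not abelian. Thus $[J,J]$ is dense in $J$. Since $[X,[J,J]]\subset[I,J]\subset J$, we see that $J$ is an ideal of $X$. Hence $J=I$.
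\end{proof}

We denote the ideal in (b) by $S(m;\un;\omega)$ for a volume form and by $H(m;\un;\omega)$ for a symplectic form. Counting monomials shows that, for each of the five types, the growth is the number of infinite heights.

\section{Preliminaries: Conformal algebras}\label{sec2}

In this section $p$ is odd.

\subsection{Main definitions} A {\em Lie conformal algebra} is an $\FF[\d]$-module $R$ with a bracket $R\otimes R\to R[\lambda]$ such that
\begin{align*}
&[\d a_\lambda b]=-\lambda[a_\lambda b],\qquad [a_\lambda \d b]=(\lambda+\d)[a_\lambda b],\qquad [a_\lambda b]=-[b_{-\lambda-\d}a],\\
&[a_\lambda[b_\mu c]]=[[a_\lambda b]_{\lambda+\mu}c]+[b_\mu[a_\lambda c]].
\end{align*}
In other words, it is a Lie pseudoalgebra \cite{BDK} over the polynomial Hopf algebra $\FF[\d]$. It is {\em finite} if it is a finitely generated module, and {\em simple} if it is non-abelian and has no nonzero proper ideals. The derived algebra $R'$ is spanned by the coefficients of all brackets. Torsion elements are central, so a simple finite $R$ is a free module.

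\subsection{Annihilation algebras} Let $R$ be free with basis $a_1,\dots,a_e$, and write $[{a_i}_\lambda a_j]=\sum_kQ_{ij}^k(\lambda,\d)a_k$. The {\em annihilation algebra} $\ca(R)=\bigoplus_i\co(1;\infty)a_i$ has the derivation $\d(fa_i)=-f'a_i$ and the bracket
\begin{equation}\label{eq.ann}
[fa_i,ga_j]=\sum_k\bigl(Q_{ij}^k(\d_f,-\d_f-\d_g)\,fg\bigr)a_k,
\end{equation}
where $\d_f$ differentiates only $f$ and $\d_g$ only $g$.

Consider pairs $(\cg,\d)$ of a linearly compact Lie algebra and a derivation. We call such a pair {\em finite} if $\cg^*$ is a free $\FF[\d]$-module of finite rank. The bracket of $\cg$ is dual to a map $\delta:\cg^*\to\cg^*\otimes\cg^*$ that intertwines $\d$ with $\d\otimes1+1\otimes\d$. For a finite pair, $\delta$ is given by polynomials in two variables, so the bracket has the form (\ref{eq.ann}) for unique $Q_{ij}^k$. The Lie axioms for (\ref{eq.ann}) are the conformal axioms for the $Q_{ij}^k$. Thus $\ca$ is an equivalence between free finite Lie conformal algebras and finite pairs; this is the duality with differential Lie coalgebras from \cite{BDK}. We denote the inverse by $\cc$. As $\FF[\d]$-modules, $\cc(\cg)$ and $\cg^*$ are dual to each other.

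\subsection{Reconstruction} We say that $\cg$ is {\em $\d$-simple} if it is non-abelian and has no nonzero proper closed $\d$-stable ideals. The {\em saturation} of a submodule $I$ of an $\FF[\d]$-module $A$ is the preimage of the torsion of $A/I$.

\begin{proposition}\label{prop.reconstruct} The map $\cg\mapsto\cc(\cg)'$ is a bijection between the isomorphism classes of finite $\d$-simple pairs and those of simple finite Lie conformal algebras. Its inverse sends $R$ to the quotient of $\ca(R)$ by its center.
\end{proposition}

\begin{proof} For nonzero polynomials $f,g$ we have
\begin{equation*}
[f(\d)a_\lambda\, g(\d)b]=f(-\lambda)g(\lambda+\d)[a_\lambda b],
\end{equation*}
and multiplication by $f(-\lambda)g(\lambda+\d)$ is injective on $A[\lambda]$ for any $\FF[\d]$-module $A$. This gives the following. Let $R$ be a subalgebra of finite codimension in a free finite algebra $\tilde R$, let $I$ be an ideal of $R$, and let $\tilde I$ be its saturation in $\tilde R$. Then
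\begin{equation}\label{eq.sat}
[\tilde R_\lambda\tilde I]\subset I[\lambda].
\end{equation}
Moreover, $R$ is abelian only if $\tilde R$ is.

Let $R$ be simple, and let $J$ be a proper closed $\d$-stable ideal of $\ca=\ca(R)$. Then $N=J^\perp$ is a nonzero submodule of $\ca^*$ with $\delta N\subset N\otimes N$. Let $\tilde N$ be its saturation. The map $\tilde N\to(\ca^*/\tilde N)\otimes\ca^*$ induced by $\delta$ kills $N$ and has a torsion-free target, so it is zero. By skew-symmetry, $\delta\tilde N\subset\tilde N\otimes\tilde N$. Since $\tilde N$ is a direct summand of $\ca^*$, it defines a nonzero quotient of $R$. Hence $\tilde N=\ca^*$, that is, $J$ is finite-dimensional. The centralizer of $J$ is a closed $\d$-stable ideal of infinite dimension, so $J$ is central.

It follows that the center $Z$ is the largest proper closed $\d$-stable ideal, and that $\dim Z<\infty$. The pair $\cg=\ca/Z$ is finite. It is not abelian, since $\cg^*$ has nonzero proper submodules. So it is $\d$-simple. The map $R\to\cc(\cg)$ is injective with finite-dimensional cokernel, and (\ref{eq.sat}) with $I=R$ gives $R=\cc(\cg)'$.

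Conversely, let $\cg$ be finite and $\d$-simple, and put $\tilde R=\cc(\cg)$. If $I\neq 0$ is as in (\ref{eq.sat}), then $\tilde R/\tilde I$ is a free quotient algebra of smaller rank, and its annihilation algebra is a quotient of $\cg$. So $\tilde I=\tilde R$. Thus $I$ has finite codimension and contains $\tilde R'$. Applying this first to $R=\tilde R$ and then to $R=\tilde R'$, we find that $\tilde R'$ has finite codimension and is simple. The map $\ca(\tilde R')\to\cg$ is onto. Its kernel is central by the above, and $\cg$ has no center. So the two constructions are mutually inverse.
\end{proof}

\subsection{Examples of conformal algebras} 

\begin{example} For a finite-dimensional Lie algebra $\fs$, the {\em current algebra} $\cur\fs$ is $\FF[\d]\otimes\fs$ with $[a_\lambda b]=[a,b]$ for $a,b\in\fs$. Its annihilation algebra is $\Hom_\FF(\FF[\d],\fs)$, with the bracket
\begin{equation}\label{eq.conv}
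[a,b](\d^j)=\sum_i\binom{j}{i}[a(\d^i),b(\d^{j-i})]
\end{equation}
and the derivation $(\d a)(h)=a(h\d)$.
\end{example}

\begin{example}\label{ex.induced} Let $(L,D)$ be a finite pair and $\varphi$ a monic $p$-polynomial. Let $\varphi(\d)$ act on $L$ as $D$. Since $\varphi$ is additive, (\ref{eq.conv}) makes $\Hom_{\FF[\varphi(\d)]}(\FF[\d],L)$ into a Lie algebra. It is a finite pair, with dual $\FF[\d]\otimes_{\FF[\varphi(\d)]}L^*$. The corresponding conformal algebra is obtained from $\cc(L,D)$ by replacing each $Q_{ij}^k(\lambda,\d)$ with $Q_{ij}^k(\varphi(\lambda),\varphi(\d))$. We denote its derived algebra by $R(L,D,\varphi)$.

For $L=W(1;\infty)$, $D=\ad\d_1$ and $\varphi=t$ this is the Virasoro algebra, $[a_\lambda a]=(\d+2\lambda)a$.
\end{example}

\begin{example} The bracket $[a_\lambda a]=(\lambda\d^p-\lambda^p\d)a$ defines a Lie conformal algebra of rank one. By (\ref{eq.sat}) its derived algebra is simple. Identify $\co(1;\infty)$ with $\co(2;(1,\infty))$ by sending $x^{(i+pj)}$ to $x_1^{(i)}x_2^{(j)}$, $i<p$. Then (\ref{eq.ann}) becomes the Poisson bracket $\d_2f\,\d_1g-\d_1f\,\d_2g$. So Hamiltonian algebras appear already in rank one.
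\end{example}

\section{Simple linearly compact Lie algebras}\label{sec3}

\subsection{Commuting derivations}\label{ss.comm} In this subsection $(L,L_0)$ is any transitive pair.

\begin{lemma}\label{lem.kernel} Let $x\in L$ be even, and suppose that its image $v\in V$ acts injectively on $M_j$ for all large $j$. Then there is a nonzero $p$-polynomial $\varphi$ such that $\ker\varphi(\ad x)+L_0=L$.
\end{lemma}

\begin{proof} Let $T$ be the transpose of $\ad x$. We need $\varphi(T)L^*\cap F_{-1}=0$. Choose $j_0\geq0$ such that $\deg T\xi=\deg\xi+1$ whenever $\deg\xi\geq j_0$, and put $d=\dim F_{j_0-1}$. The torsion submodule of the $\FF[T]$-module $L^*$ lies in $F_{j_0-1}$, so it is finite-dimensional. Let $\varphi$ be a $p$-polynomial of degree greater than $d$ that kills it.

If $\xi$ is not a torsion element, then $\xi,T\xi,\dots,T^d\xi$ do not all lie in $F_{j_0-1}$. From the first term of degree $\geq j_0$ on, the degrees of the $T^i\xi$ increase strictly. Hence $\deg\varphi(T)\xi\geq j_0$, and $\varphi(T)\xi\notin F_{-1}$.
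\end{proof}

\begin{theorem}\label{thm.noether} Let $(L,L_0)$ be a transitive pair of growth $r$.

(a) There are commuting derivations $D_1,\dots,D_r$ of $L$, each a $p$-polynomial in an inner derivation, such that $L^*$ is a finitely generated $\FF[D_1,\dots,D_r]$-module.

(b) $L$ contains an increasing chain of finite-dimensional subalgebras with dense union.
\end{theorem}

\begin{proof} (a) Suppose that for some $k<r$ we have commuting derivations $D_i=\varphi_i(\ad x_i)$, $i\leq k$, with $\varphi_i\neq0$, such that
\begin{itemize}
\item their joint kernel $C$ satisfies $C+L_0=L$;
\item the module $M/(v_1,\dots,v_k)M$ has Krull dimension $r-k$, where $v_i$ is the image of $x_i$ in $V$.
\end{itemize}
Both $M(C)$ and $M/(v_1,\dots,v_k)M$ are finitely generated graded $S(V_{\bar0})$-modules. Choose $v_{k+1}\in V_{\bar0}$ outside all their associated primes other than the irrelevant ideal. Then $v_{k+1}$ acts injectively on both modules in large degrees. Lift it to an even element $x_{k+1}\in C$, and let $\varphi_{k+1}$ be given by Lemma~\ref{lem.kernel} applied to $C$. The derivation $D_{k+1}=\varphi_{k+1}(\ad x_{k+1})$ of $L$ commutes with $D_1,\dots,D_k$, because they kill $x_{k+1}$. Both conditions now hold for $k+1$.

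After $r$ steps, $M$ is finitely generated over $\FF[v_1^{d_1},\dots,v_r^{d_r}]$, where $d_i=\deg\varphi_i$. The transpose of $D_i$ raises the degree by at most $d_i$, and acts on $M$ as a nonzero multiple of $v_i^{d_i}$. This proves (a).

(b) For nonzero $p$-polynomials $\psi_1,\dots,\psi_r$, the joint kernel $C_\psi$ of the derivations $\psi_i(D_i)$ is a subalgebra. It is dual to $L^*/\sum_i\psi_i(D_i)L^*$, so it is finite-dimensional. Any two such subalgebras lie in a third.

By Krull's intersection theorem, for each $N$ the polynomial ring has an ideal $\fa$ of finite codimension with $\fa L^*\cap F_{N-1}=0$. This ideal contains a nonzero $p$-polynomial $\psi_i$ in each variable, and then $C_\psi+L_N=L$.
\end{proof}

\subsection{Finite-dimensional simple subalgebras}\label{ss.simple} From now on $L$ is simple and infinite-dimensional, $L_0$ is a maximal open subalgebra, and $s$ is as in Lemma~\ref{lem.ideals}.

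\begin{lemma}\label{lem.socle} Let $C$ be a finite-dimensional subalgebra with $C+L_N=L$, $N\geq s+3$, and let $\fs$ be a minimal ideal of $C$. Then $\fs$ is simple, $\fs+L_{N-1}=L$, and $C/\fs$ is nilpotent.
\end{lemma}

\begin{proof} Since $L$ is simple, Lemma~\ref{lem.ideals} gives $\fs+L_{N-1}=L$. Applied again, it gives $J+L_{N-2}=L$ for a minimal ideal $J$ of $\fs$. Then $[L,L]\subset[J,J]+L_0$. As $L_0$ is not an ideal, $[J,J]\neq0$, and so $[J,J]=J$. Now
\begin{equation*}
[C,J]\subset[[C,J],J]\subset[\fs,J]\subset J.
\end{equation*}
Thus $J=\fs$, and $\fs$ is simple. Finally, $C=\fs+C\cap L_1$, and $C\cap L_1$ is nilpotent.
\end{proof}

\begin{theorem}\label{thm.approx} In any characteristic $p>0$, a simple linearly compact Lie superalgebra contains a chain $\fs_1\subset\fs_2\subset\dots$ of finite-dimensional simple subalgebras with dense union.
\end{theorem}

\begin{proof} We may assume that it is infinite-dimensional. By Theorem~\ref{thm.noether}(b) there are finite-dimensional subalgebras $C_1\subset C_2\subset\dots$ with $C_k+L_{s+2+k}=L$. Let $\fs_k$ be a minimal ideal of $C_k$. By Lemma~\ref{lem.socle} it is simple and $\fs_k+L_{s+1+k}=L$. Its image in the nilpotent algebra $C_{k+1}/\fs_{k+1}$ is zero, so $\fs_k\subset\fs_{k+1}$.
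\end{proof}

\begin{remark} In characteristic $0$ the finite-dimensional subalgebras of $\FF[[t]]\frac{d}{dt}$ have dimension at most $3$, so both Theorem~\ref{thm.noether}(b) and Theorem~\ref{thm.approx} fail.
\end{remark}

\subsection{The natural subalgebra} We return to Lie algebras and fix a chain $\{\fs_k\}$ as in Theorem~\ref{thm.approx}. A priori the natural subalgebra of $\fs_k$ has nothing to do with the topology of $L$. The next lemma relates them.

\begin{lemma}\label{lem.open} For every $c$ there is an integer $N$ with the following property. Let $\fs$ be a finite-dimensional simple subalgebra with $\fs+L_N=L$, and let $\fq$ be a maximal subalgebra of $\fs$ of codimension at most $c$. Then $\fq=\fs\cap P$ for a subalgebra $P$ of $L$ containing $L_N$.
\end{lemma}

\begin{proof} Choose $n\geq s+3$ with $\dim L/L_{n-1}>c^2$, and put $N=n+c$. Suppose that $\fq+L_n=L$. By Lemma~\ref{lem.socle}, $\fq$ contains a simple subalgebra of dimension greater than $c^2$. It must act trivially on $\fs/\fq$. So it lies in the term $\fq_1$ of the canonical filtration of $(\fs,\fq)$. This is impossible, as $\fq_1$ is nilpotent.

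Hence the $c+1$ nested subspaces $\fq+L_j$, $n\leq j\leq N$, have codimensions between $1$ and $c$ in $L$. Two consecutive ones coincide, say $P=\fq+L_j=\fq+L_{j+1}$. Then
\begin{equation*}
[P,P]=[\fq+L_{j+1},\fq+L_{j+1}]\subset\fq+L_j=P.
\end{equation*}
Since $\fs+P=L\neq P$, the subalgebra $\fs\cap P$ of $\fs$ is proper. It contains $\fq$, so it equals $\fq$.
\end{proof}

\begin{lemma}\label{lem.bound} Let $\fs$ be a finite-dimensional simple Lie algebra with a proper subalgebra $\fq$ of codimension $c$. If a simple restricted Lie algebra $\fa$ is a quotient of a subalgebra $\fb\subset\fs$, then $\dim\fa\leq p^{2c}$.
\end{lemma}

\begin{proof} The image of $\fb\cap\fq$ in $\fa$ has codimension at most $c$. If it is proper, it lies in a maximal subalgebra of $\fa$, which is self-normalizing and therefore restricted. The restricted $\fa$-module induced from the trivial module of this subalgebra is faithful and has dimension at most $p^c$.

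If the image is all of $\fa$, then the nilpotent ideal $\fb\cap\fq_1$ of $\fb\cap\fq$ maps to zero, and $\dim\fa\leq\dim\fq/\fq_1\leq c^2$.
\end{proof}

For the rest of the section let $p>3$.

\begin{proposition}\label{prop.chain} After passing to a subsequence and changing the maximal open subalgebra $L_0$, we may assume the following.

(a) All $\fs_k$ are of the same type $W$, $S$, $H$, $K$ or Melikyan, with the same $m$.

(b) Each of the heights $n_i^{(k)}$ of $\fs_k$ is either independent of $k$ or tends to infinity, and at least one tends to infinity.

(c) $\fs_k+L_0=L$, and $\fs_k\cap L_0$ is the natural subalgebra of $\fs_k$, for all $k$.
\end{proposition}

\begin{proof} The subalgebras $\fs_k\cap L_0$ have a fixed positive codimension, while $\dim\fs_k\to\infty$. By Lemma~\ref{lem.bound}, only finitely many $\fs_k$ are classical. An algebra of type $W$, $S$, $H$ or $K$ with $m\geq3$ has $\spl_{2\lfloor(m-1)/2\rfloor}$ as a subquotient, so the same lemma bounds $m$. Now (a) and (b) follow from Theorem~\ref{thm.bwsp}.

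Let $c$ be the common codimension of the natural subalgebras, and let $N$ be given by Lemma~\ref{lem.open}. Discarding initial terms, assume that $\fs_1+L_{N+1}=L$. The natural subalgebra of $\fs_1$ is $\fs_1\cap P$ for a subalgebra $P\supset L_N$.

For every $k$, intersection with $\fs_k$ is a bijection between the subspaces of $L$ containing $P$ and the subspaces of $\fs_k$ containing $\fs_k\cap P$. For two such subspaces $A,B$ of $L$ we have $[A,B]+P=[A\cap\fs_k,B\cap\fs_k]+P$, because $[L,L_{N+1}]\subset P$. It follows that $P$ is maximal in $L$, and that each $\fs_k\cap P$ is maximal in $\fs_k$, with the same codimension and depth as for $k=1$. By Theorem~\ref{thm.natural} it is the natural subalgebra. Replace $L_0$ with $P$.
\end{proof}

Put $\un=\lim\un^{(k)}$. The union of the $\fs_k$ is dense, so for each $j$ we have $\fs_k+L_j=L$ for all large $k$.

\subsection{Passing to the limit} The three types without parameters are handled by comparing truncations, as in \cite{GS}.

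\begin{proposition}\label{prop.rigid} If the $\fs_k$ are of type $W$, $K$ or Melikyan, then $L$ is isomorphic to $W(m;\un)$, $K(m;\un)$ or $\cm(\un)$, respectively.
\end{proposition}

\begin{proof} Let $X$ be the proposed algebra, with the canonical filtration defined by its non-negative part $X_0$. For $j\geq1$ the bracket induces a map $X/X_j\times X/X_j\to X/X_{j-1}$, and likewise for $L$. Let $T_j$ be the set of linear isomorphisms $X/X_j\to L/L_j$ that identify the filtrations and these brackets.

Each $\fs_k$ embeds in both $X$ and $L$, and both induce on it the canonical filtration of its natural subalgebra. For large $k$ it maps onto $X/X_j$ and onto $L/L_j$. Hence $T_j\neq\emptyset$.

The set $T_j$ is a torsor under the algebraic group $G_j$ of automorphisms of $X/X_j$ with its filtration and bracket. For $i\geq j$, the image of $T_i$ in $T_j$ is a coset of the image of $G_i$, which is a closed subgroup of $G_j$. These cosets decrease with $i$, so they stabilize. The stable images form an inverse sequence of non-empty sets and surjective maps. An element of its limit is an isomorphism $X\to L$.
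\end{proof}

\begin{proposition}\label{prop.forms} If the $\fs_k$ are of type $S$ or $H$, then $L$ is isomorphic to $S(m;\un;\omega)$ or $H(m;\un;\omega)$, respectively, for an admissible form $\omega$.
\end{proposition}

\begin{proof} Choose $N\geq1$ such that $N\geq p^{n_i}$ for all finite $n_i$, and fix $k$ with $\fs_k+L_N=L$. By Lemma~\ref{lem.extend}, the embedding $\fs_k\subset W(m;\un^{(k)})\subset W$ of Theorem~\ref{thm.bwsp} extends to $L$. So we regard $L$ as a closed subalgebra of $W$, with $L_j=L\cap W_j$.

First we show that $L\subset W(m;\un)$. Let $n_i$ be finite. Then $n_i=n_i^{(k)}$, and $z_i$ commutes with $\fs_k$. So $y\mapsto[z_i,y]$ is an $\fs_k$-module map $L\to W$ that vanishes on $\fs_k$. It sends $L_N$, and hence all of $L$, into $W_0$. By Lemma~\ref{lem.coind} it is zero.

Next we construct $\omega$. The algebra $\gr_0L=\gr_0\fs_k$ is $\sli_m$ or $\spl_m$, so it kills $\omega_0$. Lemma~\ref{lem.coind}, applied to the trivial $L$-module, gives an $L$-invariant form $\omega$ with $\omega(0)=\omega_0$. It also shows that an invariant form is determined by its value at the origin. In type $H$, the value of $d\omega$ at the origin is an $\spl_m$-invariant $3$-form. A suitable element of $\spl_m$ acts on $3$-forms with eigenvalues among $\pm1,\pm3$. As $p>3$, we get $d\omega=0$.

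The operator $z_i$ acts on forms as a $p^{n_i}$th power of the Lie derivative along $\d_i$, so it commutes with $L$. Thus $z_i\omega$ is invariant. The $\gr_0L$-invariant constant forms of this degree are the multiples of $\omega_0$. Therefore $z_i\omega=c_i^{p^{n_i}}\omega$ for some $c_i\in\FF$. Put $\ell=\sum c_ix_i$, summing over the finite heights. Then all $z_i$ kill $e^{-\ell}\omega$, so $\omega$ is admissible.

We now have $L\subset X=W(m;\un)^\omega$, and we bound the codimension. The component $\gr_jX$ is contained in the component of degree $j$ of $W(m;\un)^{\omega_0}$. Fix $j_1$, and take $k'$ so large that in all degrees $j\leq j_1$ the algebra $W(m;\un)^{\omega_0}$ agrees with $G=W(m;\un^{(k')})^{\omega_0}$ and $\gr L$ agrees with $\gr\fs_{k'}$. By Theorem~\ref{thm.bwsp}(2) for $\fs_{k'}$,
\begin{equation*}
\sum_{j\leq j_1}(\dim\gr_jX-\dim\gr_jL)\leq\dim G/G^{(2)}\leq m+1.
\end{equation*}
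Hence $\dim X/L\leq m+1$. Being simple and infinite-dimensional, $L$ acts trivially on $X/L$. So $L$ is a simple closed ideal of $X$, and it must be the smallest one.
\end{proof}

\begin{theorem}\label{thm.cartan} Let $p>3$. Up to isomorphism, the infinite-dimensional simple linearly compact Lie algebras are the following, where at least one height is infinite:
\begin{enumerate}
\item $W(m;\un)$, $m\geq1$;
\item $S(m;\un;\omega)$, $m\geq3$, with $\omega$ an admissible volume form;
\item $H(m;\un;\omega)$, $m\geq 2$ even, with $\omega$ an admissible symplectic form;
\item $K(m;\un)$, $m\geq3$ odd;
\item $\cm(\un)$, for $p=5$.
\end{enumerate}
\end{theorem}

\begin{proof} These algebras are simple by Proposition~\ref{prop.examples}. The list is complete by Theorem~\ref{thm.approx} and Propositions~\ref{prop.chain}, \ref{prop.rigid} and~\ref{prop.forms}.
\end{proof}

\begin{corollary} Let $p>3$, and let $\fg$ be an infinite-dimensional simple Lie algebra, without topology, that has a proper subalgebra of finite codimension. Then $\fg$ is a dense subalgebra of one of the algebras in Theorem~\ref{thm.cartan}.
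\end{corollary}

\begin{proof} Complete $\fg$ in the canonical filtration of a maximal subalgebra of finite codimension. This gives a primitive pair. By Lemma~\ref{lem.ideals} a nonzero closed ideal of the completion is open, so it meets $\fg$ and hence contains it.
\end{proof}

\section{Simple Lie conformal algebras}\label{sec4}

In this section $p$ is odd. By Proposition~\ref{prop.reconstruct}, we have to describe the finite $\d$-simple pairs.

\subsection{Differentiably simple algebras} The following is a version of the theorems of Block \cite{Blo} and Cartan--Guillemin \cite{G1}, and the proof follows their pattern.

\begin{proposition}\label{prop.block} The $\d$-simple linearly compact Lie algebras are the algebras $\Hom_B(\FF[\d],L)$ with bracket (\ref{eq.conv}), where $L$ is simple and linearly compact, and either $B=\FF$, or $B=\FF[\varphi(\d)]$ for a monic $p$-polynomial $\varphi$ and $\varphi(\d)$ acts on $L$ as a derivation $D$. The algebra $B$ and, up to isomorphism, the algebra $L$ with its $B$-action are uniquely determined.
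\end{proposition}

\begin{proof} Let $\cg$ be $\d$-simple. Then $[\cg,\cg]$ is dense, so by Lemma~\ref{lem.quot}(a) there is a simple quotient $\pi:\cg\to L$. Let $I$ be its kernel. If some nonzero $p$-polynomial in $\d$ preserves $I$, let $\varphi$ be a monic one of least degree $q$, and put $B=\FF[\varphi(\d)]$. Otherwise put $q=\infty$ and $B=\FF$.

The map $a\mapsto(h\mapsto\pi(ha))$ is a continuous homomorphism $\cg\to\Hom_B(\FF[\d],L)$ commuting with $\d$, so it is injective. Its components are the maps $\pi_j=\pi\d^j$, $0\leq j<q$. The subspaces $I_j=\bigcap_{i<j}\ker\pi_i$ are closed ideals, and $[I_i,I_j]\subset I_{i+j}$. To prove surjectivity, we show by induction that $\pi_j(I_j)=L$ for $j<q$. For $b\in I_j$ we have $\pi_j[a,b]=[\pi a,\pi_jb]$. So $\pi_j(I_j)$ is a closed ideal, and it suffices to show that it is nonzero. Let $j>0$.

If $j$ is not a power of $p$, choose $0<i<j$ with $\binom ji\neq0$ in $\FF$. For $a\in I_i$ and $b\in I_{j-i}$ we have $\pi_j[a,b]=\binom ji[\pi_ia,\pi_{j-i}b]$, and this can be made nonzero.

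Let $j$ be a power of $p$, possibly $j=1$, and suppose that $\pi_j(I_j)=0$. By induction $(\pi_0,\dots,\pi_{j-1})$ maps $\cg$ onto $L^j$, so $\pi_j=\sum_{i<j}T_i\pi_i$ for continuous linear maps $T_i:L\to L$. Since $\d^j$ is a derivation,
\begin{equation}\label{eq.leibniz}
\pi_j[a,b]=[\pi_ja,\pi b]+[\pi a,\pi_jb].
\end{equation}
Take $b\in I$, and take $a$ with $\pi_ia=0$ for $0<i<j$. Then (\ref{eq.leibniz}) reads
\begin{equation*}
\sum_{0<i<j}T_i[\pi a,\pi_ib]=\sum_{0<i<j}[\pi a,T_i\pi_ib].
\end{equation*}
Here $\pi a$ and the $\pi_ib$ are arbitrary. By Lemma~\ref{lem.quot}(b), $T_i$ is a scalar $c_i$ for $i>0$. For $a,b\in I$, (\ref{eq.leibniz}) now gives
\begin{equation*}
\sum_{0<l<i<j}c_i\binom il[\pi_la,\pi_{i-l}b]=0.
\end{equation*}
So $c_i\binom il=0$ for $0<l<i$, and $c_i=0$ unless $i$ is a power of $p$. Thus $\d^j-\sum_{0<i<j}c_i\d^i$ is a $p$-polynomial that preserves $I$ and has degree less than $q$. This is a contradiction.

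Conversely, let $\cg=\Hom_B(\FF[\d],L)$, with $\pi$ the evaluation at $1$. A nonzero closed $\d$-stable ideal $J$ satisfies $\pi(J)=L$. Then the closed subspace $\pi_j(J\cap I_j)$ contains $[L,L]$ for all $j<q$, so $J=\cg$.

Finally, suppose that a simple quotient map of $\cg$ does not kill $I$. Since $[I,I_j]\subset I_{j+1}$, it is then surjective on every $I_j$. This is impossible, as $\bigcap I_j=0$. So $I$ is the only maximal closed ideal, and it determines $L$, $B$ and $D$ as above.
\end{proof}

\subsection{Derivations} It remains to decide when these pairs are finite.

\begin{lemma}\label{lem.der} Let $L$ be an infinite-dimensional simple linearly compact Lie algebra with a proper open subalgebra $L_0$, and let $D$ be a derivation. The pair $(L,D)$ is finite if and only if $L$ has growth $1$ and $D$ preserves no proper open subspace. If $L$ has growth $1$, such a derivation exists.
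\end{lemma}

\begin{proof} Regard $N=L^*$ as an $\FF[t]$-module, with $t$ the transpose of $D$. Then $D$ preserves no proper open subspace exactly when $N$ is torsion-free.

Suppose that $N$ is free with a finite basis $\{\xi_k\}$, and let $N^{(j)}$ be the span of the $t^i\xi_k$ with $i\leq j$. We have
\begin{equation}\label{eq.delta}
\delta(f(t)\xi)=f(t_1+t_2)\delta(\xi),\qquad t_1=t\otimes1,\quad t_2=1\otimes t.
\end{equation}
So there is $c$ such that the coadjoint action maps $N^{(j)}$ into $N^{(j+c)}$ for all $j$. As $F_j$ is generated from $F_{-1}$ in $j+1$ steps, $\dim F_j$ grows linearly.

Conversely, let the growth be $1$ and let $N$ be torsion-free. Choose $c$ with $DL_c\subset L_0$. Induction on $j$, using $[Dx,y]=D[x,y]-[x,Dy]$, gives $DL_{j+c}\subset L_j$ for all $j\geq0$. So $t$ raises degrees by at most $c$, and linear growth forces $N$ to have finite rank $e$.

Choose $\FF[t]$-independent elements $\xi_1,\dots,\xi_e\in N$. They embed $N$ in $\FF(t)^e$. They also embed $N\otimes N$ in the space of $e^2$-tuples of rational functions with denominators of the form $g_1(t_1)g_2(t_2)$. Let $g$ be a common denominator of this form for all $\delta(\xi_k)$. With $u=t_1+t_2$, write $g\delta(\xi_k)=\sum_it_1^iB_{ik}(u)$, where $B_{ik}\in\FF[u]^{e^2}$. For $\xi=\sum f_k(t)\xi_k\in N$, (\ref{eq.delta}) gives
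\begin{equation*}
g\delta(\xi)=\sum_it_1^i\sum_kf_k(u)B_{ik}(u).
\end{equation*}
The left side has no poles along the lines $u=\mathrm{const}$. Hence $\sum_kf_kB_{ik}$ is polynomial for every $i$. Since $[L,L]$ is dense, $\delta$ is injective, so the matrix $(B_{ik})$ has rank $e$ over $\FF(u)$. By Cramer's rule the $f_k$ have a denominator independent of $\xi$. So $N$ is finitely generated, and therefore free.

For existence, take the derivation given by Theorem~\ref{thm.noether}(a). The torsion submodule $N_0$ of $N$ is finite-dimensional. The module $(N/N_0)\otimes N$ is torsion-free over $\FF[u]$, so $\delta N_0\subset N_0\otimes N_0$. Thus $N_0^\perp$ is an open ideal of $L$, and $N_0=0$.
\end{proof}

\begin{theorem}\label{thm.conformal} Let $p>3$. Up to isomorphism, the simple finite Lie conformal algebras are the following:
\begin{enumerate}
\item $\cur\fs$, where $\fs$ is a finite-dimensional simple Lie algebra;
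\item $R(L,D,\varphi)$, where $L$ is an algebra from Theorem~\ref{thm.cartan} with exactly one infinite height, $D$ is a derivation of $L$ preserving no proper open subspace, and $\varphi$ is a monic $p$-polynomial.
\end{enumerate}
Every such $L$ occurs. The two cases are disjoint, and the conformal algebra determines the isomorphism class of $\fs$ in case (1), and $\varphi$ and the isomorphism class of $(L,D)$ in case (2).
\end{theorem}

\begin{proof} By Propositions~\ref{prop.reconstruct} and~\ref{prop.block}, simple finite Lie conformal algebras correspond bijectively to the algebras $\Hom_B(\FF[\d],L)$ whose dual $\FF[\d]\otimes_BL^*$ is free of finite rank. This means that $L^*$ is free of finite rank over $B$. For $B=\FF$ we obtain (1). For $B=\FF[\varphi(\d)]$ we obtain (2), by Example~\ref{ex.induced}, Lemma~\ref{lem.der} and Theorem~\ref{thm.cartan}.
\end{proof}

\end{document}
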